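\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bfF}{\mathbf F}
\newcommand{\bfL}{\mathbf L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\scB}{\mathscr B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}

\title[Deformations of singular minimal hypersurfaces]{Deformations of Minimal Hypersurfaces with Non-isolated or Borderline Stable Singularities}
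\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a nondegenerate singular minimal hypersurface survives small changes of the ambient metric.

First, we prove that it does if the singularities are strongly isolated with strictly minimizing tangent cones. Strict stability of the cones is not needed, as Z.~Wang conjectured.

Second, we prove the same for singular sets of arbitrary dimension and shape, provided that the blow-ups are strictly minimizing and strictly stable in a uniform sense. We verify this for edges modeled on quadratic cones and for Simon's singularities along arbitrary closed sets.

Lastly, when the singularities are isolated and modeled on minimizing quadratic cones, we show that the deformed hypersurface is unique and depends continuously on the metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

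A smooth closed minimal hypersurface without Jacobi fields survives every small change of the metric, by the implicit function theorem; see \cite{White91}. From dimension $7$ on, the hypersurfaces produced by minimization or min-max may be singular. The argument then breaks down, because nearby solutions need not have the same singularities \cite{HS}. (See \cite{CLW} for the different question of when the singularities themselves survive.)

Throughout, $\Sigma$ is a closed, two-sided, locally stable minimal hypersurface with optimal regularity in a closed Riemannian manifold $(M^{n+1},g)$, $n\geq 7$.

\medskip
\noindent\textbf{$\bullet$ Local Existence.}

\begin{Def}\label{def:pers}
Call $\Sigma$ \textbf{persistent} if for every $\epsilon>0$ there is $\delta>0$ with the following property. Every smooth metric $g'$ with $\|g'-g\|_{C^3}\le\delta$ admits a closed, two-sided, locally stable minimal hypersurface $\Sigma'$ with optimal regularity, which lies in the $\epsilon$-neighborhood of $\Sigma$ and satisfies
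\[
\bfF(\Sigma',\Sigma)\le\epsilon,\qquad \ind(\Sigma')\le\ind(\Sigma).
\]
\end{Def}

A singular point is \emph{strongly isolated} if it has a multiplicity one tangent cone which is smooth away from the origin. Wang \cite[Theorem 1.2]{Wang} proved persistence, for $C^4$ perturbations and without the index bound, when all singularities are strongly isolated and
\begin{enumerate}[(1)]
\item $\Sigma$ is nondegenerate;
\item the tangent cones are strictly minimizing;
\item the tangent cones are strictly stable.
\end{enumerate}
To our knowledge this is the strongest earlier result. Wang explains why (2) cannot simply be deleted, and conjectures that (3) can \cite[Proposition 8.1 and (P4.1)]{Wang}. We prove this conjecture, and we also allow non-isolated singularities.

For the latter we need a form of (2) and (3) that makes sense for any hypersurface. Let $z$ be the signed distance to $\overline\Sigma$, and let
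\[
\rho(y):=\sup\{r\le 1:\ B_r(y)\cap\Sing(\Sigma)=\emptyset,\ \ |A_\Sigma|\le 1/r\text{ on }\Sigma\cap B_r(y)\}
\]
be the regularity scale. For hypersurfaces of $\RR^{n+1}$ we drop the restriction $r\le1$.

\begin{Def}\label{def:sub}
A \textbf{$\Lambda$-subcalibration} for $\Sigma$ on an open set $O$ is a measurable vector field $X$ on $O$ such that
\[
|X|\le1,\qquad |X-\nabla z|\le\Lambda\frac{|z|}{\rho},\qquad \sgn(z)\dv X\ge\frac{|z|}{\Lambda\rho^2}.
\]
The last inequality is meant in the sense of distributions on $O\setminus\overline\Sigma$.
\end{Def}

A \textbf{blow-up} of $\Sigma$ at $p$ is a varifold limit of $s_j^{-1}(\Sigma-y_j)$, in normal coordinates at $p$, where $y_j\to p$ and $s_j\to0$.

\begin{Thm}\label{thm:main}
Suppose that $\Sigma$ is nondegenerate, and that each $p\in\Sing(\Sigma)$ satisfies one of the following.
\begin{enumerate}
\item[(A)] The point $p$ is strongly isolated and its tangent cone is strictly minimizing.
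\item[(B)] For some $\Lambda$, every nonzero blow-up at $p$ is a multiplicity one boundary with optimal regularity which has a $\Lambda$-subcalibration on $\RR^{n+1}$.
\end{enumerate}
Then $\Sigma$ is persistent.
\end{Thm}

At a strongly isolated point, (B) is equivalent to (2) and (3) together. This follows from Lemmas \ref{lem:ineq} and \ref{lem:leaf} and from Niu's characterization of such cones \cite{Niu}. In general (B) places no restriction on the dimension or the regularity of the singular set, and it can be checked in the following situations.

\begin{Prop}\label{prop:crit}
Condition (B) holds at $p$ in each of these cases.
\begin{enumerate}[(i)]
\item Near $p$, the singular set is an $l$-dimensional $C^1$ submanifold along which the density is constant. Some tangent cone at $p$ is $\bC\times\RR^l$ with multiplicity one, where $\bC$ is a minimizing quadratic cone.
\item In a smooth chart centered at $p$, in which $g(p)$ is Euclidean, $\Sigma$ lies in the closure of one side of $\bC\times\RR^l$. Here $\bC$ is a regular, strictly minimizing and strictly stable cone, and the density of $\Sigma$ at $p$ is less than twice that of $\bC$.
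\end{enumerate}
\end{Prop}

Case (ii) covers every singular point of Simon's examples \cite{Simon23}, whose singular set is an arbitrary closed subset of $\RR^l$. No singular minimizing hypercone is known to violate (3). So part (A) settles the conjecture, while the new concrete examples come from (B); see Remark \ref{rem:ex}.

\medskip
\noindent\textbf{$\bullet$ Local Minimizing Property.}
The main step in case (B) is that subcalibrations pass from the blow-ups to the hypersurface itself. Write $E=\{z<0\}$, and let $P$ denote perimeter.

\begin{Thm}\label{thm:min}
If (B) holds at $p$, then $\Sigma$ has a $\Lambda'$-subcalibration on a neighborhood $O$ of $p$, for some $\Lambda'$. Consequently
\[
P(F;O)-P(E;O)\ge\frac1{\Lambda'}\int_{F\triangle E}\frac{|z|}{\rho^2}\qquad\text{whenever }F\triangle E\Subset O .
\]
\end{Thm}

Local minimality near strongly isolated singularities goes back to \cite[Theorem 4.4]{HS} and \cite[Theorem 1.6]{Wang}. Subcalibrations were used for quadratic cones in \cite{DPa,DM}, and for all regular cones satisfying (2) and (3) in \cite{Niu}. Liu \cite{Liu} used them to show that Simon's examples are area-minimizing. Theorem \ref{thm:min} recovers the local form of Liu's result.

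\medskip
\noindent\textbf{$\bullet$ Uniqueness.}
Problems (P4.1) and (P4.2) of \cite{Wang} also ask whether the nearby hypersurface is unique, and whether it can be chosen continuously in the metric.

\begin{Thm}\label{thm:uniq}
Suppose that $\Sigma$ is nondegenerate, and that each singular point has a minimizing quadratic cone as a multiplicity one tangent cone. Then there are $\epsilon,\delta>0$ such that every smooth $g'$ with $\|g'-g\|_{C^4}<\delta$ admits exactly one stationary integral varifold $V_{g'}$ with $\bfF(V_{g'},|\Sigma|)\le\epsilon$. The map $g'\mapsto V_{g'}$ is continuous.
\end{Thm}

The closest earlier result is due to Nandakumaran and Sz\'ekelyhidi \cite{NS}. They proved uniqueness in the Euclidean unit ball for boundary data close to the link of such a cone.

\medskip
\paragraph{\textbf{Organization of the Article}}
Section \ref{sec:prelim} fixes notation and states the results we quote.

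Section \ref{sec:iso} introduces mean convex barriers of finite energy and constructs them under (A). Joining a Hardt--Simon leaf to an exterior graph along a convex corner is an idea from \cite[\S5]{Wang}. Section \ref{sec:sub} proves Theorem \ref{thm:min} and constructs barriers under (B).

Section \ref{sec:minmax} shows that barriers alone imply persistence. As in \cite{White94} and \cite[\S6]{Wang}, the saddle structure is found by adding a finite rank term to the area. We run min-max for the Allen--Cahn energy; see \cite{Gua}, and see \cite{JS,DPi} for local versions. The proof in \cite{Wang} uses (3) to estimate area near the singular set. We avoid such estimates by a one-parameter perturbation and Sard's theorem, in the spirit of Struwe's monotonicity trick \cite{Struwe}.

Section \ref{sec:app} completes the proofs and lists what remains open.

\section{Preliminaries}\label{sec:prelim}

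Optimal regularity means that $\Sigma$ has finite area, that it is the regular part of its closure, and that $\Sing(\Sigma)=\overline\Sigma\setminus\Sigma$ has dimension at most $n-7$. As in \cite[\S5]{Wang}, we take two-sided to mean that $\overline\Sigma$ divides a compact smooth neighborhood $N$ into two sides. The function $z$ and the set $E$ are defined in $N$.

For compact $K\subset\Sigma$, the words \emph{over $K$} refer to Fermi coordinates $(x,z)$ in a thin tube about $K$. The mean curvature $H$ of a boundary is the divergence of the outer normal. Thus the region below the graph of a small function $v$ has $H=-Lv$ up to quadratic terms, where
\[
L=\Delta+|A_\Sigma|^2+\operatorname{Ric}(\nu,\nu).
\]

The function $\rho$ is $1$-Lipschitz and vanishes exactly on $\Sing(\Sigma)$. By Allard's theorem, it converges locally uniformly under multiplicity one convergence. The lower density bound and a covering argument give, for any Borel set $A$,
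\begin{equation}\label{eq:tube}
|A\cap\{|z|<s\}|\le Cs\,\cH^n(\Sigma\cap B_{2s}(A)).
\end{equation}
In particular $s^{-1}|\{0<\pm z<s\}|\to\cH^n(\Sigma)$ as $s\to0$.

\subsection{Geometry of hypercones}\label{sub:cones}
Let $\bC\subset\RR^{m+1}$ be a non-flat minimizing cone which is \emph{regular}, that is, smooth away from $0$. Use polar coordinates $(r,\theta)$. Let $\phi_1(\theta)>0$ be the first eigenfunction of $-\Delta-|A|^2$ on the link, with eigenvalue $\mu_1<0$. Then
\begin{equation}\label{eq:ind}
L_\bC(r^a\phi_1)=(a-\gamma^+)(a-\gamma^-)r^{a-2}\phi_1,\qquad
\gamma^\pm=-\tfrac{m-2}2\pm\sqrt{\tfrac{(m-2)^2}4+\mu_1}<0 .
\end{equation}
The cone is \emph{strictly stable} if $\gamma^+>\gamma^-$.

By \cite[Theorem 2.1]{HS}, the two sides of $\bC$ are foliated by the dilates of smooth minimizing hypersurfaces $S_\pm$, whose position vectors are nowhere tangent. Near infinity, $S_\pm$ is the graph of $\pm h_\pm$ over $\bC$. We call $\bC$ and these dilates the \emph{leaves} of $\bC$. By \cite[Theorem 3.2]{HS}, $\bC$ is \emph{strictly minimizing} if and only if there are $c_\pm>0$ such that, as $r\to\infty$,
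\begin{equation}\label{eq:HS}
h_\pm=\begin{cases}(c_\pm+o(1))\,r^{\gamma^+}\phi_1&\text{if }\gamma^+>\gamma^-,\\
(c_\pm+o(1))\,r^{\gamma^+}\log r\;\phi_1&\text{if }\gamma^+=\gamma^-.\end{cases}
\end{equation}
These expansions may be differentiated.

A \emph{quadratic cone} is a minimal cone over a product of two round spheres. The minimizing ones are strictly minimizing and strictly stable, and all Jacobi fields on their links come from rotations; see \cite{ES}. So they are \emph{rigid}: a stationary integral cone close enough to one of them is a rotation of it. We use two Liouville theorems.

\begin{Thm}\label{thm:liou}
Let $V\ne0$ be a stationary integral varifold of codimension one in a Euclidean space.
\begin{enumerate}[(a)]
\item \cite{ES,SS} If a minimizing quadratic cone $\bC$ is a multiplicity one tangent cone of $V$ at infinity, then $V$ is congruent to a leaf of $\bC$.
\item \cite[Theorem 1.1 and Remark 1.2]{ESz} Let $\bC$ be regular, strictly minimizing and strictly stable. Suppose that $V$ is supported in the closure of one side of $\bC\times\RR^l$, and that its density at infinity is less than twice that of $\bC$. Then $V=|S\times\RR^l|$ for a leaf $S$.
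\end{enumerate}
\end{Thm}

\subsection{Linear analysis of the Jacobi operator}
Let $Q(v)=\int|\nabla v|^2-(|A_\Sigma|^2+\operatorname{Ric}(\nu,\nu))v^2$, and let $\ind(\Sigma)$ be its index on $C_c^\infty(\Sigma)$. Local stability gives $Q\ge-C\|\cdot\|_{L^2}^2$. Following \cite[\S3]{Wang}, let $\scB\subset L^2(\Sigma)$ be the completion of $C^\infty_c(\Sigma)$ for the squared norm $Q+(C+1)\|\cdot\|^2_{L^2}$. Call $\Sigma$ \textbf{nondegenerate} if $\scB$ contains no nonzero solution of $Lv=0$.

Let $W$ be open with $\partial W\cap\Sing(\Sigma)=\emptyset$. A function $u\in L^2(\Sigma\cap W)$ has \textbf{finite energy} if there are Lipschitz functions $0\le\eta_k\le1$ such that
\[
\int u^2|\nabla\eta_k|^2\to0,
\]
where each $\eta_k$ vanishes near $\Sing(\Sigma)$, and $\eta_k=1$ outside neighborhoods shrinking to $\Sing(\Sigma)$. This holds if $\int u^2/\rho^2<\infty$, as one sees by using cut-offs in $\rho$.

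\begin{Lem}\label{lem:lin}
Suppose that $\Sigma$ is stable in a neighborhood of $\Sing(\Sigma)$. Then $I:=\ind(\Sigma)$ is finite. Choose $\varphi=(\varphi_1,\dots,\varphi_I)$ in $C_c^\infty(\Sigma)$ with $Q(\varphi_i,\varphi_k)=-\delta_{ik}$, and put
\[
\psi:=L\varphi,\qquad \pi(v):=\int_\Sigma v\psi\in\RR^I .
\]
Assume that $\Sigma$ is nondegenerate. Let $v$ be smooth, with $Lv$ compactly supported, and with $|v|\le u$ near $\Sing(\Sigma)$ for some $u$ of finite energy. If
\[
\int vLv\ge2|\pi(v)|^2,
\]
in particular if $Lv=0$, then $v=0$.
\end{Lem}

\begin{proof}
By \cite{FCS} there is a smooth $\phi>0$ on $\Sigma$ with $L\phi=0$ outside a compact smooth domain $K$. For $\eta\in C_c^\infty(\Sigma)$,
\[
Q(\phi\eta)=\int\phi^2|\nabla\eta|^2-\int\eta^2\phi L\phi\ge c\int_K|\nabla\eta|^2-C\int_K\eta^2 .
\]
So $I<\infty$ by Rellich's theorem.

For compactly supported Lipschitz $\eta$ we have $Q(\eta v)=\int v^2|\nabla\eta|^2-\int\eta^2vLv$. Taking $\eta=\eta_k-\eta_l$ shows that $\eta_kv$ is Cauchy in $\scB$. Hence $v\in\scB$ and $Q(v)=-\int vLv$.

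For $f\in\scB$, the function $f-\pi(f)\cdot\varphi$ is $Q$-orthogonal to every $\varphi_i$. Since the $\varphi_i$ span a maximal negative subspace,
\[
Q^*(f):=Q(f)+|\pi(f)|^2=Q(f-\pi(f)\cdot\varphi)\ge0 .
\]
The hypothesis says that $Q^*(v)\le-|\pi(v)|^2$. So $\pi(v)=0$, and $v$ lies in the kernel of $Q^*$. Thus $Lv=0$, and $v=0$.
\end{proof}

\subsection{The Allen--Cahn equation}
Let $\Psi(s)=18s^2(1-s)^2$ on $[-1,2]$. Extend it smoothly with quadratic growth and $-18\le\Psi''\le C$. Put
\[
\cE_\eps(w)=\int\frac\eps2|\nabla w|^2+\frac{\Psi(w)}\eps .
\]
The profile $q$ defined by $q'=6q(1-q)$, $q(0)=\frac12$ satisfies
\begin{equation}\label{eq:q}
q''=\Psi'(q),\qquad \Psi''(q)=36(1-q'),\qquad\int_\RR (q')^2=1 .
\end{equation}

\begin{Thm}\label{thm:AC}
Let $w_\eps$, $\eps\to0$, be uniformly bounded solutions of
\[
-\eps\Delta w_\eps+\eps^{-1}\Psi'(w_\eps)+f_\eps=0
\]
on an open subset of a Riemannian manifold. Assume that $\cE_\eps(w_\eps)$ is bounded and that $f_\eps\to f$ in $C^1$. Then the following hold along a subsequence.
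\begin{enumerate}[(a)]
\item We have $w_\eps\to1_F$ in $L^1_{loc}$ for some set $F$. The varifolds with weight $\eps|\nabla w_\eps|^2$ and planes $(\nabla w_\eps)^\perp$ converge to an integral varifold $V$, and $2\Psi(w_\eps)/\eps$ converges to $\|V\|$. Moreover $\|V\|\ge|D1_F|$ and $\delta V(Y)=-\int_F\dv(fY)$. In particular the mean curvature of $V$ is bounded by $|f|$.
\item If $f_\eps=0$ and the Morse indices are at most $I$, then $\spt V$ is the closure of a locally stable minimal hypersurface with optimal regularity and index at most $I$.
\end{enumerate}
\end{Thm}

Part (a) is from \cite{HT,Ton,RT}; see \cite{BW} for the Riemannian setting. Part (b) is from \cite{TW,Gua,Hie,Gas}. The proofs of both parts are local.

\begin{Thm}[\cite{LS}, {\cite[Chapter 10]{Gh}}]\label{thm:LS}
Let $\cJ$ be a $C^2$ Palais--Smale functional on a Hilbert space, with Fredholm Hessian at its critical points. Let $\bfL$ be its min-max value over the continuous maps of the closed $I$-ball with given boundary values. If $\bfL$ exceeds the maximum of $\cJ$ on these boundary values, then $\cJ$ has a critical point at level $\bfL$ with Morse index at most $I$.
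\end{Thm}

\section{One-sided deformations near strongly isolated singularities}\label{sec:iso}

An open set $G$ is \emph{uniformly mean convex in $W$} if there is $\kappa>0$ with the following property. Each $y\in W\cap\partial G$ lies on the boundary of a smooth domain which contains $G$ near $y$ and has
\[
H\ge\kappa(1+|A|)\quad\text{at }y .
\]
This property is preserved by $C^1$-small changes of the metric.

\begin{Def}\label{def:bar}
Let $W\subset N$ be open with $\partial W\cap\Sing(\Sigma)=\emptyset$, and let $\Sigma$ be stable in $W$. We say that $\Sigma$ \textbf{has barriers} in $W$ if there are a continuous function $u>0$ of finite energy on $\Sigma\cap W$ and, along a sequence $t\to0$, open sets $G_t^\pm\subset W$ such that:
\begin{enumerate}
\item[(G1)] $W\cap\{\pm z\le0\}\subset G^\pm_t\subset\{\pm z<\delta_t\}$, where $\delta_t\to0$;
\item[(G2)] each $G_t^\pm$ is uniformly mean convex in $W$;
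\item[(G3)] for every compact $K\subset\Sigma\cap W$ there is $c_K>0$ such that, for small $t$,
\[
\{\pm z\le c_Kt\}\subset G_t^\pm\subset\{\pm z<tu\}\qquad\text{over }K .
\]
\end{enumerate}
\end{Def}

\begin{Prop}\label{prop:iso}
If (A) holds at $p$, then $\Sigma$ has barriers in every small ball about $p$, and they exist for all small $t$.
\end{Prop}

\begin{proof}
By \cite{Simon83}, near $p$ the hypersurface is a graph over its tangent cone $\bC$, and its rescalings converge smoothly to $\bC$ away from $0$. Use the graph to transfer $r,\theta,\phi_1$ to $\Sigma$. Put $|v|_*=|v|/r+|\nabla v|+r|\nabla^2v|$. Where $|v|_*$ is small, the graph of $v$ has
\begin{equation}\label{eq:quad}
|H+Lv|\le C|v|_*^2/r .
\end{equation}

\textbf{Step 1.} We find $\gamma<0$, $\delta>0$, a function $u>0$ of finite energy near $p$, and functions $v_t$ with the following properties. First, for a fixed $\theta_0$,
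\begin{equation}\label{eq:blow}
\frac{u(sr,\theta)}{u(s,\theta_0)}\to\frac{r^\gamma\phi_1(\theta)}{\phi_1(\theta_0)}\quad\text{in }C^\infty_{loc}\text{ as }s\to0,
\qquad\text{and}\qquad \frac{h_\pm}{r^\gamma}\to\infty\quad\text{as }r\to\infty .
\end{equation}
Second, in a fixed ball about $p$, wherever $tu\le\delta r$ we have $tu/2\le v_t\le tu$ and the graph of $v_t$ has $H>0$.

Suppose that $\bC$ is strictly stable. Take $\gamma\in(-\frac{n-2}2,\gamma^+)$, $u=r^\gamma\phi_1$ and $v_t=tu$. Then $\int u^2/r^2<\infty$, and $-Lu\ge cu/r^2$ near $p$ by \eqref{eq:ind}. The claims follow from \eqref{eq:HS} and \eqref{eq:quad}.

Suppose instead that $\gamma^+=\gamma^-$, and put $\gamma=-\frac{n-2}2$. Stability gives a positive Jacobi field $u^*$ on some $\{r<2r_0\}$. Solve $Lu_k=0$ on $\{1/k<r<r_0\}$, with $u_k=u^*$ on the outer boundary and $u_k=0$ on the inner one. By the maximum principle, $u_k$ increases to a Jacobi field $u$ with $0<u\le u^*$. The quotient $\eta_k=u_k/u$ solves $\dv(u^2\nabla\eta_k)=0$. Therefore
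\[
\int u^2|\nabla\eta_k|^2=\int_{\{r=r_0\}}u^2\,\partial_{\mathbf n}\eta_k\to0 .
\]

Every positive Jacobi field on $\bC$ is a multiple of $r^\gamma\phi_1$. Indeed, its first Fourier coefficient is $r^\gamma(a+b\log r)$, and positivity forces $b=0$. By the Harnack inequality the field is then at most $Cr^\gamma$, which excludes all higher modes. This fact, the Harnack inequality and \eqref{eq:HS} give \eqref{eq:blow}. In particular $u\le Cr^{\gamma-1/2}$, so $u\in L^2$. The cut-offs $\min\{1,2\eta_k\}$ now show that $u$ has finite energy.

Put $u_1=u^2/(r\phi_1)$. Since $L_\bC(r^{2\gamma-1}\phi_1)=(\gamma-1)^2r^{2\gamma-3}\phi_1$, \eqref{eq:blow} gives $Lu_1\ge cu^2/r^3$ near $p$. Let
\[
v_t=tu-Kt^2u_1 .
\]
Where $Ktu\le r$ we have $|v_t|_*\le Ctu/r$, with $C$ independent of $K$. By \eqref{eq:quad}, $H\ge(cK-C')t^2u^2/r^3$ there. Take $K$ large, and then $\delta$ small.

\textbf{Step 2.} By \eqref{eq:blow}, near $p$ the function $u/r$ decreases in $r$, and it tends to $\infty$ as $r\to0$. So we can choose $s=s(t)\to0$ with $tu(s,\theta_0)=s\phi_1(\theta_0)$. Then $s^{-1}tu(sr,\theta)\to r^\gamma\phi_1$. Fix $R$ so large that $tu\le\delta r$ on $\{r\ge Rs/2\}$ for small $t$.

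Choose a dilate $S$ of $S_+$ so close to $\bC$ that it is a graph outside $B_{R/2}$, of height less than $\frac14r^\gamma\phi_1$ at $r=R$. By \eqref{eq:blow}, its height exceeds $2r^\gamma\phi_1$ at $r=R'$, for some $R'>R$. Since $S$ carries a positive Jacobi field, we can solve $L_S\xi=-1$ on a compact domain containing $S\cap B_{3R'}$. Moving this domain by a small positive multiple of $\xi$ gives a hypersurface $\tilde S$ with $H>0$. It still lies strictly above $\bC$ and satisfies the two height inequalities.

Place $s\tilde S$ in $M$ by normal coordinates at $p$. For small $t$, it has $H>0$ and lies strictly above $\overline\Sigma$ in $B_{2R's}(p)$. It is below the graph of $v_t$ at $r=Rs$, and above it at $r=R's$.

Let $G_t^+$ be the region below $s\tilde S$ for $r\le Rs$, below both hypersurfaces for $Rs\le r\le R's$, and below the graph of $v_t$ for $r\ge R's$. Define $G_t^-$ in the same way on the other side. Then (G1)--(G3) hold, with $2u$ in place of $u$.
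\end{proof}

\section{Subcalibrations and the local minimizing property}\label{sec:sub}

\subsection{Subcalibrations of the models}

\begin{Lem}\label{lem:ineq}
If $\Sigma$ has a $\Lambda$-subcalibration on a relatively compact open set $O$, and $F\triangle E\Subset O$, then
\[
P(F;O)-P(E;O)\ge\Lambda^{-1}\int_{F\triangle E}|z|/\rho^2 .
\]
\end{Lem}

\begin{proof}
Let $\chi_\tau=\min\{1,(z/\tau-1)^+\}$. Test the divergence inequality with $\chi_\tau\phi$, where $0\le\phi\in C_c^\infty(O)$. Letting $\phi\to1_{F\setminus E}$ strictly in $BV$, we get
\[
\frac1\Lambda\int_{F\setminus E}\chi_\tau\frac z{\rho^2}+\frac1\tau\int_{O\cap F\cap\{\tau<z<2\tau\}}X\cdot\nabla z\le P(F;O\cap\{z>0\}).
\]
Let $f_\pm$ be the traces of $1_F$ on $\Sigma\cap O$ from the two sides. As $\tau\to0$, the second term tends to $\int_{\Sigma\cap O}f_+$. Here we use that $X-\nabla z\to0$ over compact subsets of $\Sigma$, and that the contribution of a small neighborhood of $\Sing(\Sigma)$ is small by \eqref{eq:tube}.

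The same argument on the other side gives
\[
\frac1\Lambda\int_{E\setminus F}\frac{|z|}{\rho^2}+\int_{\Sigma\cap O}(1-f_-)\le P(F;O\cap\{z<0\}).
\]
Add these two inequalities to $\int_{\Sigma\cap O}(f_--f_+)\le P(F;\Sigma\cap O)$.
\end{proof}

For the cone itself, the next lemma is essentially contained in \cite{Niu}, where the Hardt--Simon calibration is also corrected by a field tangent to the leaves. We need it for all leaves, with one constant.

\begin{Lem}\label{lem:leaf}
Let $\bC\subset\RR^{m+1}$ be regular, strictly minimizing and strictly stable. There is $\Lambda=\Lambda(\bC)$ such that $S\times\RR^l$ has a $\Lambda$-subcalibration on $\RR^{m+1+l}$, for every leaf $S$ and every $l\ge0$.
\end{Lem}

\begin{proof}
We may assume that $l=0$. Put $\gamma=\gamma^+$. Define $f=\pm\lambda^{1-\gamma}$ on $\lambda S_\pm$, and $f=0$ on $\bC$. Let $Y=\nabla f/|\nabla f|$. We write $\sim$ for comparability up to constants depending on $\bC$.

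On $S_\pm$, the Jacobi field $x\cdot Y$ does not vanish, and $|x\cdot Y|\sim r^\gamma$ by \eqref{eq:HS}. Euler's identity and homogeneity give $|\nabla f|\sim r^{-\gamma}$ off $\bC$. The leaves have $|A|\le C/r$. Also $\nabla_YY=\nabla^\top\log|\nabla f|$, which is bounded by $C/r$ by the gradient estimate for $x\cdot Y$. Thus $Y$ extends across $\bC\setminus\{0\}$ with $|\nabla Y|\le C/r$, and $\dv Y=0$ weakly in $\RR^{m+1}$.

By scaling, let $S=\{f=a\}$ with $a\in\{0,\pm1\}$. Put $R=(r^2+a^2)^{1/2}$. Then
\[
\rho\sim R,\qquad |f-a|\sim R^{-\gamma}|z|,\qquad |Y-\nabla z|\le C|z|/R .
\]
For the middle relation, integrate $\nabla f$ along the shortest segment to $S$ to get one inequality. For the other, follow the flow of $\pm Y$ to $S$ if $|f-a|\ll R^{1-\gamma}$, and use $|z|\le CR$ otherwise.

Let $x^\top=x-(x\cdot Y)Y$ and
\[
Z=(f-a)\,|\nabla f|\,R^{2\gamma-2}x^\top .
\]
This field is bounded and tangent to the leaves, so its divergence has no singular part on $\bC$. For any field $T$ tangent to the leaves, $\dv(|\nabla f|T)=|\nabla f|\dv_{\rm leaf}T$. Since the leaves are minimal,
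\[
\dv_{\rm leaf}(R^{2\gamma-2}x^\top)=R^{2\gamma-2}\Big(m+(2\gamma-2)\frac{|x^\top|^2}{R^2}\Big)\ge(m-2+2\gamma)R^{2\gamma-2}.
\]
Strict stability says that $m-2+2\gamma>0$. Hence
\[
\sgn(z)\dv Z\ge c\,(r/R)^{-\gamma}\,|z|/R^2 .
\]

Let $\vartheta=\min\{(f-a)^2R^{2\gamma-2},\frac14\}$. Then $|\nabla\vartheta|\le C|z|/R^2$, and $|Z|^2\le K\vartheta$ for some $K$. If $a\ne0$, then $\vartheta=\frac14$ on a ball $B_{2r_0}$ disjoint from $S$, on which $\sgn z=-a$. In that case choose $\eta\in C_c^\infty(B_{2r_0})$ equal to $1$ on $B_{r_0}$. For small $\tau>0$, set
\[
X=(1-K\tau^2\vartheta)Y+\tau Z-a\tau^3\eta\,x .
\]
Since $Z\perp Y$, the sum of the first two terms has squared length at most $1-K\tau^2\vartheta/2$. So $|X|\le1$. Clearly $|X-\nabla z|\le C|z|/R$.

Finally, if $a\neq0$, then $\sgn(z)\dv X\ge(m+1)\tau^3$ on $B_{r_0}$. In all other cases $r\sim R$, and $\sgn(z)\dv X\ge(c\tau-C\tau^2)|z|/R^2$.
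\end{proof}

\subsection{From the blow-ups to the hypersurface}
Subcalibrations can be glued. Let $\{\eta_i\}$ be a Lipschitz partition of unity, locally finite on $\{\rho>0\}$, and let $X_i$ be a $\Lambda$-subcalibration near $\spt\eta_i$. Since $\sum\nabla\eta_i=0$,
\[
\dv\sum\eta_iX_i=\sum\eta_i\dv X_i+\sum\nabla\eta_i\cdot(X_i-\nabla z).
\]
Therefore
\begin{equation}\label{eq:glue}
\sum|\nabla\eta_i|\le\frac1{2\Lambda^2\rho}\quad\Longrightarrow\quad\sum\eta_iX_i\text{ is a }2\Lambda\text{-subcalibration}.
\end{equation}

We state the next result for sequences, since Theorem \ref{thm:uniq} needs this.

\begin{Prop}\label{prop:loc}
Let $g_j\to g$ in $C^4$. Let $\Sigma_j$ be $g_j$-minimal boundaries with optimal regularity, converging to $\Sigma$ with multiplicity one near $p\in\Sing(\Sigma)$. Suppose that every nonzero subsequential limit of $s_j^{-1}(\Sigma_j-y_j)$, with $y_j\to p$ and $s_j\to0$, is a multiplicity one boundary with optimal regularity which has a $\Lambda$-subcalibration.

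Then there are $\Lambda'$ and a neighborhood $O$ of $p$ such that $\Sigma_j$ has a $\Lambda'$-subcalibration on $O$ for all large $j$.
\end{Prop}

\begin{proof}
Write $z_j,\rho_j$ for the functions associated with $\Sigma_j$. By Lemma \ref{lem:ineq}, the limits $\Gamma$ are minimizing boundaries. The compactness and regularity theory of such boundaries gives $c_0=c_0(n)>0$ such that every point with $|z|\le c_0\rho$ has a unique nearest point on $\Gamma$. Put $\Lambda_1=\max\{2\Lambda,4/c_0\}$.

\textbf{Claim.} For every $R>1$ there is a neighborhood $O_R$ of $p$ with the following property. For large $j$, and for all $y\in O_R$ with $s:=\rho_j(y)>0$, the hypersurface $\Sigma_j$ has a $\Lambda_1$-subcalibration on the \emph{box} $B_{Rs}(y)\cap\{\rho_j>s/R\}$.

Suppose that this fails, along a subsequence, at points $y_j\to p$. Since $p$ is singular, $s_j=\rho_j(y_j)\to0$. Rescale by $s_j^{-1}$ about $y_j$, and pass to a limit $\Gamma$. It has $\rho(0)=1$, so it is nonzero and has a $\Lambda$-subcalibration $X$. The rescaled boxes lie in the interior of a fixed compact set $K$ disjoint from $\Sing(\Gamma)$.

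Near $K$, the rescaled $\Sigma_j$ are graphs over $\Gamma$ which tend to zero in $C^4$. Match the Fermi coordinates of $\Gamma$ and $\Sigma_j$ in a thin tube, and extend to maps which tend to the identity in $C^3$. After pulling back, we may assume the following near $K$:
\begin{itemize}
\item $\Sigma_j=\Gamma$, and $g_j$ tends to the Euclidean metric in $C^2$;
\item in a fixed thin tube, $z_j=z$ and $\nabla^{g_j}z_j=\partial_z$;
\item $z_j/z\to1$ and $\rho_j/\rho\to1$ uniformly.
\end{itemize}

Let $a_j$ be the volume density of $g_j$. Since $\Gamma$ is minimal for both metrics, $\partial_za_j=0$ on $\Gamma$. So $|\partial_za_j|\le o(1)|z|$ in the tube. The component of $X$ orthogonal to $\partial_z$ is $O(|z|)$. Hence there are $\epsilon_j\to0$ with
\[
|X(\log a_j)|\le\epsilon_j|z|,\qquad|X|_{g_j}\le1+\epsilon_jz^2\qquad\text{on }K .
\]
Outside the tube these bounds are trivial, because $|z|$ is bounded below there.

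Put $X_j=X/(1+\epsilon_jz^2)$. Then $|X_j|_{g_j}\le1$, and
\[
\dv_{g_j}X_j=(1+\epsilon_jz^2)^{-1}\dv X+O(\epsilon_j|z|).
\]
This gives the divergence inequality with constant $\Lambda_1$ for large $j$.

The bound $|X_j-\nabla z_j|\le\Lambda_1|z_j|/\rho_j$ is clear in the tube. On the rest of $\{|z|\le c_0\rho\}$, it follows from the uniform convergence $\nabla z_j\to\nabla z$. Where $|z|>c_0\rho$, it holds because the left side is at most $2$. This contradiction proves the Claim.

Now fix a large $T$. For $k\in\mathbb Z$, let $r_k=e^{-kT}$ and
\[
\alpha_k=\big(1-|k+T^{-1}\log\rho_j|\big)^+ .
\]
Then $\sum\alpha_k=1$ on $\{\rho_j>0\}$, and $\sum|\nabla\alpha_k|\le2/(T\rho_j)$. On $\spt\alpha_k$ we have $e^{-T}r_k\le\rho_j\le e^Tr_k$.

For each $k$, take a partition of unity $\{\beta_{ki}\}_i$ whose supports have diameter at most $Te^Tr_k$, with $\sum_i|\nabla\beta_{ki}|\le C(n)/(Te^Tr_k)$. The products $\alpha_k\beta_{ki}$ form a partition of unity whose gradients have sum at most $C(n)/(T\rho_j)$. The support of each product lies in the box with $R=2Te^{2T}$ about any of its points.

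Choose $T$ with $C(n)/T\le1/(2\Lambda_1^2)$. The Claim and \eqref{eq:glue} give a $2\Lambda_1$-subcalibration on $O_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Apply Proposition \ref{prop:loc} to the constant sequence, and then apply Lemma \ref{lem:ineq}.
\end{proof}

\subsection{Barriers from a subcalibration}

\begin{Prop}\label{prop:subbar}
Let $Z$ be open and closed in $\Sing(\Sigma)$, and suppose that $\Sigma$ has a $\Lambda$-subcalibration on a neighborhood $O$ of $Z$. Then $\Sigma$ has barriers in every small neighborhood $W$ of $Z$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:ineq}, $\Sigma$ is stable in $O$. Choose a smooth domain $W'$ with $W\Subset W'\Subset O$ and $\overline{W'}\cap\Sing(\Sigma)=Z$. Since $\Sigma$ has finitely many components, we may assume that none of them lies in $W'$.

Let $F_t$ minimize $P(F)-t|F|$ among the sets with $F\triangle E\subset\overline{W'}$. Recall that
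\[
P(F\cup E)+P(F\cap E)\le P(F)+P(E).
\]
By Lemma \ref{lem:ineq}, $P(E)<P(F\cap E)$ unless $E\subset F$. It follows that $E\subset F_t$.

\textbf{Step 1 (Energy estimate).} Compare $F_t$ with $E$, split $F_t\setminus E$ at the level $z=2\Lambda t$, and use \eqref{eq:tube}. This gives
\[
\frac1\Lambda\int_{F_t\setminus E}\frac z{\rho^2}\le t|F_t\setminus E|\le Ct^2+\frac1{2\Lambda}\int_{F_t\setminus E}z .
\]
Since $\rho\le1$, we obtain $\int_{F_t\setminus E}z/\rho^2\le Ct^2$.

The sets $F_t$ are almost minimizers in $W'$. So $\partial F_t\to\overline\Sigma$ locally in the Hausdorff sense, and smoothly over compact sets $K\subset\Sigma\cap W'$. There $\partial F_t$ is the graph of some $v_t\ge0$, and it has $H=t$. For small $t$ we have $\int_Kv_t^2/\rho^2\le Ct^2$, with $C$ independent of $K$. Along a sequence $t\to0$, elliptic estimates give $v_t/t\to u^+$ in $C^2_{loc}$, where
\[
u^+\ge0,\qquad Lu^+=-1,\qquad\int (u^+)^2/\rho^2<\infty .
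\]
Thus $u^+$ is positive and has finite energy.

\textbf{Step 2 (Separation).} We show that $\partial F_t$ misses $\overline\Sigma\cap W'$. Take a smooth $\phi$ with $0\le\phi\le\frac12$, vanishing near $Z$ and positive near $\partial W'$. Let $F'$ minimize $P(F)-t\int_F\phi$ in the same class. As before, $E\subset F'$. Comparing $F_t$ with $F_t\cup F'$, and $F'$ with $F_t\cap F'$, gives $F'\subset F_t$.

Suppose that $\partial F'$ meets $\Sigma\cap W'$ at some point. Its tangent cones there lie in a half-space, so it is smooth there, with $H=t\phi\ge0$. By the strong maximum principle, it coincides with $\Sigma$ nearby, and $\phi=0$ on the common part. So the contact set is open and closed in $\Sigma\cap W'$, and lies in $\{\phi=0\}$. Every component of $\Sigma\cap W'$ approaches $\partial W'$, so the contact set is empty.

Near $Z$, both $\partial F'$ and $\partial E$ are minimizing. By Simon's strict maximum principle \cite{Simon87}, minimizing hypersurfaces with disjoint regular parts have disjoint supports. So $\partial F'$ also misses $Z$. Hence $\overline\Sigma\cap W'$ lies in the interior of $F'\subset F_t$.

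\textbf{Step 3 (Mean convexity).} Let $d=\dist(\cdot,N\setminus F_t)$ and $G_t^+=W\cap\{d>\delta\}$. By Step 2 we can choose $\delta=\delta(t)\le t^2$ so that $G_t^+\supset W\cap\{z\le0\}$.

Let $y\in W\cap\partial G_t^+$. A nearest point of $\partial F_t$ is touched by a ball, so it is regular and has $H=t$. Enlarge $F_t$ slightly near that point, keeping contact there. The distance $\tilde d$ to the new boundary is smooth near $y$, and $\tilde d\ge d$ with equality at $y$. By the Riccati equation,
\[
\Delta\tilde d(y)\le-t/2,\qquad\nabla^2\tilde d(y)\le C/\delta .
\]
So at $y$ the domain $\{\tilde d>\delta\}$ has $H\ge t/2$, and its principal curvatures are at least $-C/\delta$. This gives (G2).

Construct $G_t^-$ and $u^-$ in the same way, along a subsequence. Then (G1) and (G3) hold with $u=u^++u^-$.
\end{proof}

\section{Localized min-max between barriers}\label{sec:minmax}

This section makes no assumption on the structure of the singular set.

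\begin{Thm}\label{thm:bar}
If $\Sigma$ is nondegenerate and has barriers in a neighborhood $W$ of $\Sing(\Sigma)$, then $\Sigma$ is persistent.
\end{Thm}

Let $g_j\to g$ in $C^3$ be smooth metrics. It suffices to find, along a subsequence, $g_j$-minimal hypersurfaces as in Definition \ref{def:pers} which converge to $\Sigma$.

Choose $t=t_j\to0$ from the sequence in Definition \ref{def:bar}, allowing repetitions. We let it tend to zero so slowly that
\[
\|g_j-g\|_{C^3}=o(t_j^2),
\]
and that $G^\pm_{t_j}$ are uniformly mean convex for $g_j$. Fermi coordinates always refer to $g$. Energies and mean curvatures refer to $g_j$.

We let $\eps\to0$ first and $j\to\infty$ afterwards, passing to subsequences in both. The notation $O(\eps)$ allows dependence on $j$. The notation $o(1)$ refers to the iterated limit.

\subsection{Confinement}
Since $\Sigma$ may be unstable, we use a forcing term to confine solutions over the regular part.

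Let $I,\varphi,\psi,\pi$ be as in Lemma \ref{lem:lin}. Choose compact smooth domains $K_1\subset\operatorname{int}K_2\subset\Sigma$ such that $\operatorname{int}K_1$ contains $\Sigma\setminus W$ and $\spt\varphi$. Choose $\zeta\in C_c^\infty(\Sigma;[0,1])$ equal to $1$ on $K_2$, and put $K_3=\spt\zeta$.

Fix $c>0$ smaller than the constant in (G3) for $K_3\setminus\operatorname{int}K_1$. Choose a smooth function $b\ge c$ on $K_2$, with $b=c$ near $K_1$ and $b>u$ near $\partial K_2$. Define $U^\pm\subset N$ by
\[
U^\pm=\begin{cases}\{\pm z<tc\}&\text{over }K_1,\\
G_t^\pm\cap\{\pm z<tb\}&\text{over }K_2\setminus K_1,\\
G_t^\pm\cup\{\pm z\le0\}&\text{elsewhere}.\end{cases}
\]
By (G1) and (G3), for large $j$ these are open sets containing $\{\pm z\le0\}$. Each point of $\partial U^\pm$ either lies on the graph of $\pm tb$, or lies on $W\cap\partial G_t^\pm$ and is not over $K_1$. Over $K_3$ we have $\pm z\ge ct$ on $\partial U^\pm$.

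Choose a smooth $\omega:\RR^I\to[0,\infty)$ with $\omega(a)=|a|^2$ for $|a|\le1+c\int|\psi|$, and with $|\nabla\omega|\le C_1$ everywhere. Let $\beta$ be smooth, odd and nondecreasing, with $\beta=0$ on $[-c/2,c/2]$ and $\beta=B$ on $[c,\infty)$. Call $f$ \emph{admissible} if
\begin{equation}\label{eq:f}
f=h+t\,\alpha\cdot\psi(x)+\lambda\,\zeta(x)z,\qquad h:=t\,\zeta(x)\beta(z/t),\qquad|\alpha|\le C_1,\quad0\le\lambda\le1 .
\end{equation}
Here $h$, $\psi$ and $\zeta z$ are extended to $N$ by a fixed cut-off in $z$, equal to $1$ near $z=0$.

The graphs of $\pm tb$ have $H\ge-Ct$. At the other points of $\partial U^\pm$ we have $\pm f\ge0$, and (G2) applies. So we can fix $B$, independently of $j$, such that for some $\kappa_j>0$,
\begin{equation}\label{eq:Hf}
H\pm f\ge3\kappa_j\quad\text{on }\partial U^\pm,\text{ for all admissible }f .
\end{equation}
Here $H$ is the mean curvature of a smooth supporting domain. Let $T$ be the slab $\{|z|\le ct/2\}$ over $K_1$.

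\begin{Lem}\label{lem:super}
For fixed large $j$ and small $\eps$, there are Lipschitz functions $\underline w\le\overline w$ on $N$, constant near $\partial N$, such that for every admissible $f$, weakly,
\[
-\eps\Delta\overline w+\frac{\Psi'(\overline w)}\eps+f\ge\eps^{1/2},\qquad
-\eps\Delta\underline w+\frac{\Psi'(\underline w)}\eps+f\le-\eps^{1/2}.
\]
Both take values in $[-O(\eps),1+O(\eps)]$. The function $\overline w$ is $O(\eps)$ off $U^+$, and is $1+O(\eps)$ on a neighborhood of $\{z\le0\}\cup T$ independent of $\eps$. The function $1-\underline w$ has the same two properties, with $U^-$ and $\{z\ge0\}$ in place of $U^+$ and $\{z\le0\}$.
\end{Lem}

\begin{proof}
By \eqref{eq:Hf}, there is a smooth $f^+$, constant near $\partial N$, which lies below every admissible $f$ and has $H+f^+\ge2\kappa_j$ on $\partial U^+$. Let $d$ be the $g_j$-distance to $N\setminus U^+$. For small $\delta$, Laplacian comparison with the supporting domains gives
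\[
\Delta d\le f^+-\kappa_j\quad\text{on }\{0<d<4\delta\}.
\]
This holds in the barrier sense, and so in the sense of distributions. We also require that $d>4\delta$ on $\{z\le0\}\cup T$.

Let $\tau$ be smooth, odd and nondecreasing, with $\tau(s)=s$ for $|s|\le\delta/2$, and locally constant for $|s|\ge\delta$. Put $\tilde d=\tau(d-2\delta)$ and
\[
\overline w=q(\tilde d/\eps)-\frac{\eps f^+}{36}+\eps^{3/2}.
\]
Where $|d-2\delta|\ge\delta/2$, the quantities $q'$ and $q''$ are exponentially small and $\Delta\tilde d$ is bounded above. Using \eqref{eq:q}, we find
\begin{align*}
-\eps\Delta\overline w+\frac{\Psi'(\overline w)}\eps+f^+
&= q'\,(f^+-\Delta\tilde d)+36(1-q')\eps^{1/2}+O(\eps)\\
&\ge\kappa_jq'+36(1-q')\eps^{1/2}-O(\eps)\ \ge\ \eps^{1/2}.
\end{align*}

Define $1-\underline w$ by the same formula, using $U^-$ and a smooth function $f^-$ which lies below $-f$ for every admissible $f$. Then $f^++f^-\le0$. At each point, one of the two profiles is exponentially close to $1$. Hence $\underline w\le\overline w$.
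\end{proof}

Let $\Xi$ be smooth and zero on $(-\infty,0]$, with $0\le\Xi''\le18$ and $\Xi''=18$ on $[\eps^2,\infty)$. On $H^1(N)$, define
\begin{gather*}
\cJ(w)=\frac1{t^2}\Big[\cE_\eps(w)+\frac1\eps\int\big(\Xi(w-\overline w)+\Xi(\underline w-w)\big)+\int h\,(w-1_E)\Big],\\
\Pi(w)=\frac1t\int(w-1_E)\,\psi,\qquad D(w)=\frac2{t^2}\int(w-1_E)\,\zeta z .
\end{gather*}
We shall use the functionals $\cJ+\omega(\Pi)$ and $\cJ+\sigma\chi(D)$, where $\chi$ is smooth and bounded and $0\le2\sigma\chi'\le1$. They are $C^2$ and coercive. Their gradients are compact perturbations of a linear isomorphism, and their Hessians are Fredholm. In particular they satisfy the Palais--Smale condition.

A critical point $w$ of either functional solves the Neumann problem
\begin{equation}\label{eq:EL}
-\eps\Delta w+\eps^{-1}\big(\Psi'(w)+\Xi'(w-\overline w)-\Xi'(\underline w-w)\big)+f=0
\end{equation}
with an admissible $f$. Its parameters $(\alpha,\lambda)$ are $(\nabla\omega(\Pi(w)),0)$ for the first functional, and $(0,2\sigma\chi'(D(w)))$ for the second.

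Subtract the inequality for $\overline w$ from \eqref{eq:EL}, and test with $e=(w-\overline w)^+$. Since $\Psi''\ge-18$ and $\Xi'(e)\ge18(e-\eps^2)$,
\[
\eps\int|\nabla e|^2\le(18\eps-\eps^{1/2})\int e .
\]
So $e=0$, and likewise $w\ge\underline w$. Thus every critical point satisfies $\underline w\le w\le\overline w$, and the $\Xi$-terms and their first two derivatives vanish at it.

\subsection{Linearization}
Let
\[
\mathbf m=\min\big(\cJ+\omega(\Pi)\big).
\]
Test this minimum with $q(-z/\eps)$. The $\Xi$-terms are $O(\eps)$ by Lemma \ref{lem:super}, so \eqref{eq:tube} and \eqref{eq:q} give $t^2\mathbf m\le\cH^n(\Sigma)+o(1)$. Since $|h|\le Bt$, every critical point $w$ with $\cJ(w)\le\mathbf m+1$ satisfies
\begin{equation}\label{eq:en}
\cE_\eps(w)\le\cH^n(\Sigma)+o(1).
\end{equation}

\begin{Lem}\label{lem:limit}
For each $j$ and a sequence $\eps\to0$, let $w$ be a critical point of one of the two functionals, satisfying \eqref{eq:en}. Let $V_j,F_j$ be the limits given by Theorem \ref{thm:AC}, and let $\alpha,\lambda$ be the iterated limits of the parameters.

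Then $V_j\to|\Sigma|$, $\spt V_j\to\overline\Sigma$ and $F_j\to E$. Over each compact subset of $\Sigma$, for large $j$, the varifold $V_j$ is the multiplicity one graph of a function $t_jv_j$, and $F_j$ is the region below it. Along a subsequence, $v_j\to v$ in $C^1_{loc}$, where
\begin{equation}\label{eq:v}
Lv=\zeta\beta(v)+\alpha\cdot\psi+\lambda\zeta v,\qquad|v|\le c\ \text{ on }K_1,\qquad|v|\le u\ \text{ off }K_1 .
\end{equation}
Moreover $\Pi(w)=\pi(v)+o(1)$ and $D(w)=\int\zeta v^2+o(1)$.
\end{Lem}

\begin{proof}
Outside $U^+\cap U^-$, the function $w$ is within $O(\eps)$ of $1_E$, so $\Psi(w)/\eps\to0$ there. Hence $\spt V_j$ and $F_j\triangle E$ lie in the closure of $U^+\cap U^-$, which shrinks to $\overline\Sigma$.

Now $F_j\to E$ and $\|V_j\|\ge|D1_{F_j}|$. Lower semicontinuity and \eqref{eq:en} give $\|V_j\|\to\cH^n\llcorner\Sigma$. The mean curvature of $V_j$ is at most $Ct_j$. So Allard's theorems give $V_j\to|\Sigma|$ and the graphical description.

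The graph satisfies $H+f=0$, and $v_j$ obeys the bounds in \eqref{eq:v} because of the shape of $U^\pm$. The $g_j$-mean curvature of $\Sigma$ is locally $o(t_j)$. Hence $v_j$ is bounded in $W^{2,p}_{loc}$ for all $p<\infty$, and we may divide the equation by $t_j$ and pass to the limit. The formulas for $\Pi$ and $D$ follow by integrating in $z$.
\end{proof}

\begin{Lem}\label{lem:gap}
There are $d_0>0$ and $\lambda_0\in(0,1]$ with the following property. If $v$ solves \eqref{eq:v} with $\alpha=0$ and $0\le\lambda\le\lambda_0$, and if $\int\zeta v^2\le3d_0$, then
\[
\int\zeta v^2<d_0\qquad\text{and}\qquad|v|<c/4\ \text{ on }K_3 .
\]
\end{Lem}

\begin{proof}
The solutions of \eqref{eq:v} with $\alpha=0$ and $\lambda\in[0,1]$ form a compact set in $C^1_{loc}$. So for small $d_0$, the bound $\int\zeta v^2\le3d_0$ forces $|v|<c/4$ on $K_3$. In that case $\zeta\beta(v)=0$.

If there were no suitable $\lambda_0$, we would obtain in the limit a Jacobi field $v$ with $\int\zeta v^2\ge d_0$ and $|v|\le u$ off $K_1$. This contradicts Lemma \ref{lem:lin}.
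\end{proof}

\subsection{The saddle}
Let $w_0$ minimize $\cJ+\omega(\Pi)$, and apply Lemma \ref{lem:limit} to it. Since $|\pi(v)|\le c\int|\psi|$, we have $\alpha=2\pi(v)$ and $\lambda=0$. Thus
\[
\int vLv=\int\zeta v\beta(v)+2|\pi(v)|^2\ge2|\pi(v)|^2 .
\]
By Lemma \ref{lem:lin}, $v=0$. In particular $\cJ(w_0)=\mathbf m+o(1)$.

Assume for now that $I\ge1$. Choose $\xi\in C_c^\infty((-c/2,c/2))$ equal to $1$ near $0$. Fix $a_0>0$, independently of $j$, so small that the following hold for $a\in\RR^I$ with $|a|\le a_0$. First, $\int\zeta(a\cdot\varphi)^2<d_0$. Second,
\[
\Phi_a(x,z)=\big(x,\ z+t\,\xi(z/t)\,a\cdot\varphi(x)\big)
\]
is a diffeomorphism of $N$ supported in $T$. Put $\Gamma_0(a)=w_0\circ\Phi_a^{-1}$.

\begin{Lem}\label{lem:saddle}
Uniformly for $|a|\le a_0$,
\[
\cJ(\Gamma_0(a))=\mathbf m-\tfrac12|a|^2+o(1),\qquad\Pi(\Gamma_0(a))=a+o(1),\qquad D(\Gamma_0(a))\le d_0+o(1).
\]
\end{Lem}

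\begin{proof}
On $T$ we have $h=0$, $\overline w=1+O(\eps)$ and $\underline w=O(\eps)$. So the $h$-term of $\cJ$ does not change, and the $\Xi$-terms are $O(\eps)$.

For large $j$, the map $\Phi_a$ takes the graph of $tv_j$ to the graph of $t(v_j+a\cdot\varphi)$. Since $v_j\to0$ and $\pi(a\cdot\varphi)=a$, this gives the statements about $\Pi$ and $D$.

By a change of variables and Theorem \ref{thm:AC}(a), as $\eps\to0$,
\[
\cE_\eps(\Gamma_0(a))-\cE_\eps(w_0)\to\int\Big(\frac{1+\ell^2}2\,J-1\Big)\,dV_j .
\]
Here $J$ is the Jacobian of $\Phi_a$, and $\ell$ is the length of the push-forward of the unit conormal. The convergence is uniform in $a$ by equicontinuity.

On the graph, $\Phi_a$ pushes $dz-t\,dv_j$ forward to $dz-t\,d(v_j+a\cdot\varphi)$. So $\ell=1+O(t^2)$, and $(1+\ell^2)/2=\ell+O(t^4)$. The product $\ell J$ is the tangential Jacobian. Hence the integral equals the change in the area of the graph, up to $O(t^4)$. Since $v_j\to0$ in $C^1(K_1)$ and $\|g_j-g\|_{C^3}=o(t^2)$, this change is
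\[
\tfrac12t^2Q(a\cdot\varphi)+o(t^2)=-\tfrac12t^2|a|^2+o(t^2).\qedhere
\]
\end{proof}

\subsection{Localizing the critical point}
The functional $\cJ$ may have critical points which feel the forcing term $h$, and we have no control of their energy. We avoid them by shifting their level.

\begin{proof}[Proof of Theorem \ref{thm:bar}]
Suppose first that $I\ge1$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,2d_0]$ and $\chi=1$ on $[3d_0,\infty)$. Fix $\sigma_0>0$ with $2\sigma_0\max\chi'\le\lambda_0$. For $0\le\sigma\le\sigma_0$, put
\[
\cJ_\sigma=\cJ+\sigma\chi(D),\qquad\bfL(\sigma)=\inf_\Gamma\ \max_{|a|\le a_0}\cJ_\sigma(\Gamma(a)).
\]
The infimum is over the continuous maps $\Gamma$ into $H^1(N)$ which agree with $\Gamma_0$ on $\{|a|=a_0\}$.

Take $j$ large and $\eps$ small. By Lemma \ref{lem:saddle} and degree theory, every such $\Gamma$ meets $\{\Pi=0\}$. On that set $\cJ_\sigma\ge\cJ\ge\mathbf m$. Also $\chi(D)=0$ along $\Gamma_0$. Therefore, uniformly in $\sigma$,
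\[
\max_{|a|=a_0}\cJ_\sigma(\Gamma_0(a))=\mathbf m-\tfrac12a_0^2+o(1)<\mathbf m\le\bfL(\sigma)\le\mathbf m+o(1).
\]
So the continuous function $\sigma\mapsto\bfL(\sigma)-\sigma$ is not constant on $[0,\sigma_0]$.

The critical values of $\cJ$ form a null set. Indeed, its critical points lie between $\underline w$ and $\overline w$. Hence they are critical points of $\cE_\eps+\int hw$, which is a smooth functional on $C^{2,1/2}(N)$, and they form a compact subset of that space. By Lyapunov--Schmidt reduction, they are locally critical points of its restriction to a smooth finite dimensional submanifold. So the Morse--Sard theorem applies.

We can therefore choose $\sigma\in[0,\sigma_0]$, depending on $j$ and $\eps$, such that $\bfL(\sigma)-\sigma$ is not a critical value of $\cJ$. By Theorem \ref{thm:LS}, the functional $\cJ_\sigma$ has a critical point $w$ at level $\bfL(\sigma)$, with Morse index at most $I$. If $D(w)\ge3d_0$, then $w$ would be a critical point of $\cJ$ at level $\bfL(\sigma)-\sigma$. Hence
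\[
D(w)<3d_0 .
\]

Since $\cJ(w)\le\mathbf m+1$, Lemma \ref{lem:limit} applies to $w$. The limit $v$ has $\alpha=0$, $\lambda\le\lambda_0$ and $\int\zeta v^2\le3d_0$. By Lemma \ref{lem:gap}, $\int\zeta v^2<d_0$ and $|v|<c/4$ on $K_3$. So for large $j$ and small $\eps$ we have $D(w)<2d_0$. This has two consequences:
\begin{itemize}
\item $w$ is a critical point of $\cJ$ with Morse index at most $I$;
\item $h$ vanishes on a neighborhood of $\spt V_j$.
\end{itemize}
If $I=0$, both statements hold for $w=w_0$, since $v=0$ in that case.

Thus, on a neighborhood of $\spt V_j$, the functions $w$ solve the Allen--Cahn equation with no forcing term and have index at most $I$. By Theorem \ref{thm:AC}(b), $\spt V_j$ is the closure of a locally stable $g_j$-minimal hypersurface $\Sigma_j$ with optimal regularity and index at most $I$.

By monotonicity, each component of $\Sigma_j$ has area bounded below, uniformly in $j$. So it meets the region where $V_j$ is a multiplicity one graph bounding $F_j$. The multiplicity, and the values of $1_{F_j}$ on the two sides, are constant along the component. Hence $V_j=|\Sigma_j|$ and $\overline{\Sigma_j}=\partial F_j$. Lemma \ref{lem:limit} gives the required convergence.
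\end{proof}

\section{Applications and further discussions}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the set of singular points which have a neighborhood carrying a subcalibration. It is open in $\Sing(\Sigma)$, and by Theorem \ref{thm:min} it contains every point satisfying (B). Its complement in $\Sing(\Sigma)$ is compact and consists of points satisfying (A), which are isolated. So the complement is finite and $Z$ is compact.

Cover $Z$ by finitely many neighborhoods with subcalibrations, and fix a subordinate partition of unity. Since $\rho$ vanishes on $Z$, \eqref{eq:glue} gives a subcalibration near $Z$. Propositions \ref{prop:subbar} and \ref{prop:iso} now give barriers, along a common sequence $t\to0$, in disjoint neighborhoods of $Z$ and of the remaining points. Apply Theorem \ref{thm:bar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
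Let $A$ be $\Sing(\Sigma)$ in case (i), and the axis $\{0\}\times\RR^l$ of the chart in case (ii). By monotonicity, every blow-up at $p$ has density at infinity at most $\Theta$, the density of $\Sigma$ at $p$. We first consider limits of $r_j^{-1}(\Sigma-x_j)$ with $x_j\in A$, $x_j\to p$ and $r_j\to0$.

In case (ii), such a limit is zero or a cylinder over a leaf, by Theorem \ref{thm:liou}(b).

In case (i), such a limit has density at least $\Theta$ at every point of $T_pA$. So it is a cone of the form $\bC'\times T_pA$. Choose $R_j\to0$, with $R_j\ge r_j$, such that $R_j^{-1}(\Sigma-x_j)$ converges to the given tangent cone. As $r$ decreases from $R_j$ to $r_j$, the varifolds $r^{-1}(\Sigma-x_j)$ move continuously, and they stay within $o(1)$ of the compact set of these limit cones. By rigidity, the cones congruent to $\bC\times\RR^l$ form an open and closed subset of this set. Hence the limit at scale $r_j$ is one of them.

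Now take arbitrary $y_j\to p$ and $s_j\to0$. Let $x_j\in A$ be nearest to $y_j$, at distance $d_j$. If $d_j/s_j$ is bounded, the blow-up is a translate of one of the limits above. Otherwise rescale by $d_j^{-1}$ about $x_j$. Then $y_j$ converges to a point off the axis, near which the limit is empty or smooth with multiplicity one. By Allard's theorem, the blow-up at scale $s_j$ is zero or a multiplicity one hyperplane.

A hyperplane has $\rho=\infty$, and its unit normal is a subcalibration. So (B) follows from Lemma \ref{lem:leaf}.
\end{proof}

\begin{Rem}\label{rem:ex}
If the singular points satisfy (A) or (B), nondegeneracy can be achieved by an arbitrarily small change of the metric away from them. Let $0\le\zeta\in C_c^\infty(\Sigma)$ be nonzero on each component. For the metric $(1+\frac\tau n\zeta z^2)g$, suitably cut off, $\Sigma$ is still minimal, with second variation $Q(v)+\tau\int\zeta v^2$. By unique continuation, a degenerate value $\tau>0$ has strictly smaller index than any smaller value. So by Lemma \ref{lem:lin}, only finitely many $\tau\ge0$ are degenerate.

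For example, let $\bC$ be a minimizing quadratic cone. The intersection of $\bC\times\RR^{l+1}$ with the unit sphere is singular along an $l$-sphere. It is persistent for metrics arbitrarily close to the round one.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Existence follows from Theorem \ref{thm:main}. Continuity follows from uniqueness and Allard's compactness theorem. If uniqueness fails for all $\epsilon$ and $\delta$, then there are metrics $g_j\to g$ in $C^4$ and distinct $g_j$-stationary integral varifolds $V_j,V_j'$ which both converge to $|\Sigma|$.

\textbf{Step 1 (Blow-ups).} Let $p$ be a singular point, with tangent cone $\bC$. Let $\cM$ be the compact set consisting of $0$, the multiplicity one hyperplanes, and the varifolds congruent to leaves of $\bC$. We claim that every limit of $s_j^{-1}(V_j-y_j)$, with $y_j\to p$ and $s_j\to0$, lies in $\cM$.

Fix a metric for varifold convergence. By rigidity and Allard's theorem, there is $\epsilon_0>0$ such that every stationary integral cone within $\epsilon_0$ of $\cM$ belongs to $\cM$.

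Choose $R_j\to0$ so slowly that $R_j/s_j\to\infty$ and $R_j^{-1}(V_j-y_j)\to|\bC|$. Let $r_j\in[s_j,R_j]$ be the least number such that $r^{-1}(V_j-y_j)$ is within $\epsilon_0$ of $\cM$ for all $r\in[r_j,R_j]$. Then $R_j/r_j\to\infty$.

Let $V$ be a limit of $r_j^{-1}(V_j-y_j)$. Its tangent cones at infinity are within $\epsilon_0$ of $\cM$, so they lie in $\cM$. By Theorem \ref{thm:liou}(a) and monotonicity, $V\in\cM$. On the other hand, if $r_j>s_j$, then the distance from $r_j^{-1}(V_j-y_j)$ to $\cM$ equals $\epsilon_0$. Hence $r_j=s_j$ for large $j$, which proves the claim.

It follows that, for large $j$, every tangent cone of $V_j$ near $p$ is a hyperplane or a rotation of $\bC$, with multiplicity one. So $V_j$ is a multiplicity one hypersurface with finitely many singular points. It bounds a set $E_j$, with $E_j\to E$. By Lemma \ref{lem:leaf} and Proposition \ref{prop:loc}, it has a $\Lambda'$-subcalibration on a neighborhood $O$ of $\Sing(\Sigma)$, where $\Lambda'$ and $O$ do not depend on $j$. The same is true of $V_j'=|\partial E_j'|$.

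\textbf{Step 2 (Cut and paste).} Over compact subsets of $\Sigma$, the two varifolds are graphs of functions $v_j$ and $v_j'$. The difference $e_j=v_j'-v_j$ solves a linear elliptic equation whose coefficients converge locally to those of $L$.

Choose a compact smooth domain $K\subset\Sigma$ and a function $\xi\in C_c^\infty(\operatorname{int}K;[0,1])$ which equals $1$ near $\Sigma\setminus O$. Put $c_j=\|e_j\|_{L^2(K)}$.

Let $F_j$ be the region below the graph of $\xi v_j+(1-\xi)v_j'$ over $K$, and let it agree with $E_j'$ elsewhere. Define $F_j'$ with the roles reversed. Then $F_j\triangle E_j$ and $F_j'\triangle E_j'$ are compactly contained in $O$. Expand the four area integrands about $v_j$. The terms of order zero and one cancel, and interior estimates give
\[
\big(P(F_j)-P(E_j)\big)+\big(P(F_j')-P(E_j')\big)\le C\|e_j\|^2_{C^1(\spt\xi)}\le Cc_j^2 .
\]
By Lemma \ref{lem:ineq}, the second bracket is nonnegative, and
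\[
\int_{F_j\triangle E_j}|z_j|/\rho_j^2\le Cc_j^2 ,
\]
where $z_j,\rho_j$ belong to $\partial E_j$. If $c_j=0$, this gives $E_j=E_j'$, which is excluded.

For each compact $K'\subset\Sigma$ and large $j$, it also gives $\int_{K'}e_j^2/\rho^2\le Cc_j^2$, with $C$ independent of $K'$. So a subsequence of $e_j/c_j$ converges locally uniformly to a Jacobi field $v$ with
\[
\|v\|_{L^2(K)}=1,\qquad\int_\Sigma v^2/\rho^2<\infty .
\]
This contradicts Lemma \ref{lem:lin}.
\end{proof}

\paragraph{\textbf{List of Open Problems}}
The following are not settled here.
\begin{enumerate}
\item[(P1)] Is every nondegenerate, locally area-minimizing hypersurface persistent? Theorem \ref{thm:bar} would give this if such hypersurfaces always had barriers. We do not know the answer even at a strongly isolated point whose cone is minimizing but not strictly minimizing, should such a cone exist.
\item[(P2)] Condition (B) involves blow-ups with moving centers, and it includes a form of strict stability. For general non-isolated singularities, can it be replaced by a condition on tangent cones alone? Can strict stability be removed from it?
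\item[(P3)] Does Theorem \ref{thm:uniq} hold for all strictly minimizing and strictly stable regular cones? Step 2 of its proof applies as soon as all nearby solutions have subcalibrations with a uniform constant on a fixed neighborhood of the singular set.
\end{enumerate}

\end{document}
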